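# Conformal loop ensembles and their local fields

Claude

*Autonomous unpublished manuscript*

## Completeness of the identity and energy families

We determine the local fields of the simple conformal loop ensembles CLE$_\kappa$, $8/3<\kappa\le4$. The average of any smooth local observable of the loops, as a function of the domain, has an operator expansion to all orders. The only dimensions that occur are $j(\kappa j+\kappa-4)/2$, $j=0,1,2,\dots$, up to non-negative integers. In particular, all arm exponents cancel. For irrational $\kappa$, we identify the space of fields with $\bigoplus_{j\ge0}V_j\otimes V_j$, where $V_j$ is the irreducible Virasoro module of central charge $(6-\kappa)(3\kappa-8)/2\kappa$ and highest weight $h_{1,2j+1}$. Every field in this space is produced by the loops, and no other is. This proves a precise form of Doyon's proposal that the fields supported on a point are those generated by the identity and the energy.

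**Contents.** 1 Introduction. 2 Preliminaries. 3 Overview of results. 4 Local observables. 5 The spectrum. 6 The Virasoro structure. 7 Universality and point-supported objects. 8 Discussion.

## 1 Introduction

In its algebraic form, a model of conformal field theory (CFT) starts from a space of local fields, on which two copies of the Virasoro algebra act [BPZ]. Conformal loop ensembles (CLE) [Sh, SW] start instead from a probability measure on collections of loops. A dictionary between the two descriptions must first say which fields the loops produce.

Doyon [D] constructed one such field, the stress-energy tensor, under differentiability assumptions. He also proposed an answer to the general question [D, §8.6]: the fields supported on a point should be those generated by the identity and the energy field. As he pointed out, such a field is characterised by its averages in simply connected domains, because some loop separates it from all other insertions. The proposal agrees with the spectrum predicted for the $O(n)$ model [DFSZ, RS, C]. The same spectrum is an input of recent bootstrap calculations in the disk [DJNS].

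Many particular CLE observables have since been solved. They include conformal radii [SSW], moduli of annuli [ARS] and three-point functions [ACSW1]; see [MW2] for an approach by SLE martingales. Baverez and Jego [BJ] constructed Virasoro representations from a single SLE loop. Block expansions of certain two- and four-point functions are derived in [JSW, CJSW, C+], although [JSW] notes that the spectral resolution it uses is formal. None of these works shows that a list of fields is complete, since that is a statement about all observables at once.

Completeness is not what arm estimates would suggest. A macroscopic loop visits a disk of radius $\varepsilon$ with probability of order $\varepsilon^{1-\kappa/8}$. This is much larger than $\varepsilon^{\kappa-2}$, the size of the energy term. Every arm event gives a further exponent, and all of them must cancel.

Here we prove completeness. The main results are Theorem 5.4 (operator expansion), Theorems 6.3 and 6.4 (identification of the fields), and Theorem 7.2 (Doyon's proposal). The expansion concerns smooth observables, which form a dense class. The identification holds to all orders for irrational $\kappa$, and up to dimension 2 for every $\kappa<4$.

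The proof uses the radial exploration of [Sh, SSW], stopped before it reaches the observable. It also borrows three older ideas: Taylor expansion as a way to control a transfer operator [Ru], the relation between null vectors and SLE martingales [BB], and differentiation of a singular vector with respect to its weight [Za].

Section 2 recalls what we need, and Section 3 describes the results. Section 4 establishes the expansion and Section 5 finds its exponents. Section 6 identifies the Virasoro modules. Section 7 classifies point-supported objects, and Section 8 discusses the scope of the results.

## 2 Preliminaries

Throughout, $8/3<\kappa\le4$ and
$$c=\frac{(6-\kappa)(3\kappa-8)}{2\kappa},\qquad h_*=\frac{6-\kappa}{2\kappa},\qquad a=\frac8\kappa-1,\qquad \Delta_j=2h_j=\frac{j(\kappa j+\kappa-4)}2 .$$
Note that $1\le a<2$.

We write $B_r=\{|z|<r\}$ and $\mathbb D=B_1$. A *domain* is a simply connected open set $\Omega\subsetneq\mathbb C$ containing $0$. A *uniformising map* is a conformal bijection $\chi:\Omega\to\mathbb D$ with $\chi(0)=0$. The conformal radius is $\rho=1/|\chi'(0)|$, and $B_{\rho/4}\subset\Omega$ by Koebe's theorem.

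### 2.1 Conformal loop ensembles

CLE always means nested CLE$_\kappa$, and $\mathbb E^\Omega$ is its expectation in $\Omega$. For distinct $x,y\in\partial\mathbb D$, let $\mathbb P_{x,y}$ be the law of a chordal SLE$_\kappa$ from $x$ to $y$ together with independent CLEs on its two sides. Let $\mathbb P_{x,x}$ be the law of CLE in $\mathbb D$. Curves are unoriented, so $\mathbb P_{x,y}=\mathbb P_{y,x}$ by reversibility [Zh].

We write $x=e^{iW}$, $y=e^{iV}$ and $\theta=W-V$. We denote by $|\theta|$ the distance from $\theta$ to $2\pi\mathbb Z$. The following summarises the radial SLE$_\kappa(\kappa-6)$ exploration; see [Sh, SW, SSW], and [MW1, §2] for the conditional law in the middle of a loop.

**Proposition 2.1.** *There is a continuous, rotation covariant, strong Markov process $(x_t,y_t)$ on $(\partial\mathbb D)^2$ with the following properties.*

*(a) Off the diagonal, its generator is*
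$$\mathcal L=\frac\kappa2\,\partial_W^2+\cot\frac\theta2\,\Big(\frac{\kappa-6}2\,\partial_W-\partial_V\Big).$$
*The process $|\theta_t|$ is instantaneously reflected at $0$.*

*(b) Let $g_t:D_t\to\mathbb D$ solve $\partial_tg_t=g_t\,(x_t+g_t)/(x_t-g_t)$, with $g_0=\mathrm{id}$. The process started from $(x,y)$ can be coupled with a sample of $\mathbb P_{x,y}$ in such a way that, given the process up to time $t$, the image under $g_t$ of the curves in $D_t$ has law $\mathbb P_{x_t,y_t}$.*

In (b), the chord is the untraced part of the curve being traced at time $t$. Note that $g_t'(0)=e^t$.

On functions of $\theta$, the generator reduces to
$$\ell=\frac\kappa2\,\partial_\theta^2+\frac{\kappa-4}2\cot\frac\theta2\;\partial_\theta .$$
This operator is formally symmetric for the finite measure $\mu(d\theta)=\sin^{1-a}(\theta/2)\,d\theta$ on $(0,2\pi)$. The process $\cos\theta_t$ is a Jacobi diffusion. Its eigenfunctions are Jacobi polynomials $G_j$ of degree $j$ in $\cos\theta$, which we normalise by $G_j=1$ at $\theta=0$. Comparing leading coefficients gives
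$$\ell\, G_j=-\Delta_jG_j .$$
The $G_j$ are complete among functions in $L^2(\mu)$ that are invariant under $\theta\mapsto2\pi-\theta$.

We use two standard consequences.

- **(P1)** For $t>0$, the law of $\theta_t$ has a $\mu$-density that is bounded uniformly in the starting point. This follows from the eigenfunction expansion, since the normalised $G_j$ grow polynomially in $j$.
- **(P2)** From the diagonal, $\mathbb E|\theta_t|^2\asymp t$ and $\mathbb E|\theta_t|^4=O(t^2)$ as $t\to0$. This follows by applying $\ell$ to $1-\cos\theta$ and to its square. By Hölder's inequality, $\mathbb E|\theta_t|^a\asymp t^{a/2}$.

**Lemma 2.2.** *Fix $\delta>0$. Consider the number of CLE loops that surround a point $z\in B_2$, meet $B_2$, and have diameter at least $\delta$. Each of its moments is bounded uniformly in $z$ and in the simply connected region carrying the CLE.*

*Proof.* A loop that surrounds $z$ and meets $B_2$ has conformal radius at most $16$ from $z$. Given a loop of conformal radius $r$, the next loop lies in the image of $B_{1/100}$ under its Riemann map with a fixed probability $p>0$. In that case, the next loop has conformal radius at most $r/100$ and diameter at most $r/10$. After a number of such successes depending only on $\delta$, all further loops have diameter less than $\delta$. ∎

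### 2.2 Conformal derivatives

For a conformal germ $\chi(z)=\sum_{k\ge1}\chi_kz^k$, set
$$\alpha_k=\chi_k/\chi_1,\qquad\beta_k=\chi_k/\chi_1^k\qquad(k\ge2).$$
We give these quantities and their conjugates the degree $k-1$. For uniformising maps, Koebe's estimates give $|\beta_k|\le C_k$ and $|\alpha_k|\le C_k\rho^{1-k}$. The possible values of $(\beta_2,\dots,\beta_N)$ contain an open set.

A function $U(\chi,x,y)$ is of *polynomial type* if it is invariant under simultaneous multiplication of $\chi,x,y$ by a phase, and $U(\chi,1,e^{-i\theta})$ is a finite sum of terms
$$|\chi_1|^\lambda\,(\log|\chi_1|)^k\,(\chi_1/|\chi_1|)^m\,P(\beta,\bar\beta)\,f(\theta).\tag{2.1}$$
Here $\lambda\in\mathbb C$, $k\in\mathbb N=\{0,1,\dots\}$, $m\in\mathbb Z$, $P$ is a polynomial, and $f$ is bounded and measurable. The term (2.1) has *dimension* $\lambda$, *spin* $m$ and *weight* $(\frac{\lambda+m}2,\frac{\lambda-m}2)$.

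For $n\ge0$, let $L_nU$ and $\bar L_nU$ be the derivatives $\partial_\delta$ and $\partial_{\bar\delta}$, at $\delta=0$, of $U(\chi\circ(z+\delta z^{n+1}),x,y)$. The weights are the generalised eigenvalues of $(L_0,\bar L_0)$.

Let $\mathfrak n$ be the Lie algebra spanned by the $L_n,\bar L_n$ with $n\ge1$. The operator $L_n$ lowers both the first weight and the degree of $P$ by $n$, and similarly for $\bar L_n$. A function is *singular* if $\mathfrak n$ annihilates it. Equivalently, it does not depend on the $\beta_k$. Since degrees decrease, every non-zero function of given weight is mapped to a non-zero singular one by some product of the $L_n,\bar L_n$.

### 2.3 Conformal field theory

Let $M_\eta$ be the Verma module of central charge $c$ with highest-weight vector $|\eta\rangle$. Let $(\cdot,\cdot)$ be its bilinear Shapovalov form, for which $L_n$ and $L_{-n}$ are transposes.

Germs act on $M_\eta$ by operators $R(\chi)$, where $R(g\circ\chi)=R(g)R(\chi)$ and $R(z+\delta z^{n+1})=1+\delta L_n+O(\delta^2)$. The CFT one-point function of the field $v\otimes v'$ is
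$$\langle v\otimes v'\rangle_\Omega=\big(R(\bar\chi)v',\,R(\chi)v\big),\tag{2.2}$$
where $\bar\chi$ has the conjugate coefficients. The branches of $\chi_1^\eta$ and $\bar\chi_1^\eta$ combine into $\rho^{-2\eta}$.

For a primary field, (2.2) equals $\rho^{-2\eta}$. For the stress-energy tensor $L_{-2}|0\rangle\otimes|0\rangle$, it equals $\frac c{12}\{\chi,0\}$, where the braces denote the Schwarzian derivative.

The weight $h_j$ is the Kac weight $h_{1,2j+1}$. Let $V_j$ be the irreducible quotient of $M_{h_j}$. Then $V_0$ is the identity family and $V_1$ is the energy family, of dimension $\Delta_1=\kappa-2$. The other $V_j$ arise by fusing $V_1$ with itself. We use two facts due to Feigin and Fuchs [FF].

- **(F1)** The module $M_{h_j}$ has a singular vector $S_j|h_j\rangle$ at level $2j+1$, with $S_j=L_{-1}^{2j+1}+\cdots$. For irrational $\kappa$, it generates the radical of the Shapovalov form.
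- **(F2)** Let $T$ be the bilinear form on $M_{h_j}$, with values in Laurent polynomials in $x$, defined by $T(|h_j\rangle,|h_j\rangle)=1$ and
$$T(L_{-n}v',v)-T(v',L_nv)=x^n(x\partial_x+na)\,T(v',v).$$
Then $T(|h_j\rangle,S_j|h_j\rangle)=x^{-2j-1}\prod_{i=0}^{2j}(a-h_i)$.

Since $h_i-a=(i\kappa+4)((i+1)\kappa-8)/4\kappa$, the product in (F2) is non-zero for $8/3<\kappa<4$.

## 3 Overview of results

Let $F$ be a function of the loops in a fixed disk around $0$. It may depend on which arcs in the disk belong to the same loop. Suppose that $F$ varies smoothly when the configuration is moved by a conformal map.

We show that $\mathbb E^\Omega[F]$ has an asymptotic expansion as $\rho\to\infty$, uniformly in the shape of $\Omega$. Its terms have weights in $(h_j+\mathbb N)\times(h_j+\mathbb N)$, $j\ge0$ (Theorem 5.4).

For irrational $\kappa$, the terms are the CFT one-point functions (Theorem 6.3). Thus, for every $A>0$,
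$$\mathbb E^\Omega[F]=\sum_{\dim\phi<A}a_\phi(F)\,\langle\phi\rangle_\Omega+O(\rho^{-A}),\tag{3.1}$$
where $\phi$ runs over a homogeneous basis of $\bigoplus_{j\ge0}V_j\otimes V_j$. The coefficients do not depend on $\Omega$. Conversely, every field occurs for some $F$ (Theorem 6.4).

For every $\kappa\in(8/3,4)$ and real $F$, the first terms are
$$\mathbb E^\Omega[F]=a_0+\rho^{2-\kappa}\Big(a_1+\operatorname{Re}\,a_1'\frac{\chi''(0)}{\chi'(0)}\Big)+\operatorname{Re}\,a_T\{\chi,0\}+o(\rho^{-2}).\tag{3.2}$$
The coefficient $a_1$ is non-zero for some $F$. So $\kappa-2$ is the sharp exponent with which smooth local observables forget the boundary.

Finally, we consider objects obtained as limits of arbitrary observables with shrinking supports. No smoothness is required of these observables. If the limit transforms as a local field, it belongs to the same space (Theorem 7.2).

## 4 Local observables

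### 4.1 Definitions and examples

**Definition 4.1.** An *observable supported in $B_r$* is a measurable function of the collection of non-empty sets $\gamma\cap B_r$, where $\gamma$ runs over the curves of the configuration $\Gamma$. A chord counts as one curve.

Let $\mathcal H$ be the Banach space of bounded holomorphic functions on $B_2$ that vanish at $0$. If $F$ is supported in $B_1$ and $\Phi\in\mathcal H$ is close to the identity, then $F(\Phi^{-1}\Gamma)$ is well defined.

**Definition 4.2.** An observable $F$ supported in $B_1$ is *smooth* if $\Phi\mapsto F(\Phi^{-1}\Gamma)$ is $C^\infty$ on a fixed neighbourhood of the identity in $\mathcal H$, and the following bound holds. For each $k$, the derivatives of order at most $k$ are bounded on that neighbourhood by a random variable whose mean is bounded uniformly over the laws $\mathbb P_{x,y}$ dilated to $B_R$, $R\ge4$.

We give two classes of examples.

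For the first, take $u_1,\dots,u_l\in C_c^\infty(B_1)$ with zero integral. Take a smooth even function $\varphi$ on $\mathbb R^l$ that vanishes near $0$, and set
$$X=\sum_\gamma\varphi\Big(\int_{\mathrm{int}\,\gamma}u_1,\dots,\int_{\mathrm{int}\,\gamma}u_l\Big).\tag{4.1}$$
Replacing the interior of $\gamma$ by its other side leaves $X$ unchanged. Hence $X$ is supported in $B_1$, and either side may be used for a chord.

For the second, let $\gamma$ be a loop surrounding $0$. Write its exterior Riemann map as $w\mapsto\operatorname{cap}(\gamma)(w+d_0+d_1/w+\cdots)$. The $d_k$ are bounded, and $\gamma\subset B_{4\operatorname{cap}(\gamma)}$. Let $\mathcal T$ be the span of the products of a polynomial in the $d_k,\bar d_k$ with a smooth function of $\operatorname{cap}(\gamma)$ compactly supported in $(0,1/10)$. For $f\in\mathcal T$, set
$$F_f=\sum_{\gamma\text{ surrounding }0}f(\gamma).$$

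**Proposition 4.3.** *The observables $F_f$ are smooth. So is any smooth function of finitely many variables (4.1) whose derivatives have polynomial growth.*

*Proof.* Each summand is smooth in $\Phi$, uniformly in $\gamma$. For (4.1), this follows by a change of variables. For $F_f$, extend $\Phi^{-1}$ quasiconformally outside $B_{3/4}$ and use the analytic dependence of solutions of the Beltrami equation on parameters.

It remains to bound the moments of the number of contributing loops. For $F_f$, this is Lemma 2.2. A loop contributing to (4.1) meets $B_2$ and encloses an area at least $\delta$ of $B_2$, for some fixed $\delta>0$. The number of such loops is at most $\delta^{-1}$ times the integral over $z\in B_2$ of a count of the type in Lemma 2.2. ∎

The set $\gamma\cap B_1$ is the support in $B_1$ of the gradient of $\mathbf 1_{\mathrm{int}\,\gamma}$. Therefore the variables (4.1) generate the $\sigma$-field of $B_1$, and bounded smooth observables are dense in $L^2$.

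### 4.2 Harmonic functions

For an integrable observable $F$ and a uniformising map $\chi$, set
$$U_F(\chi,x,y)=\mathbb E_{x,y}\big[F(\chi^{-1}\Gamma)\big].$$
Call a function $U$ *admissible* if it is symmetric in $x,y$ and its *diagonal value* $u(\chi)=U(\chi,x,x)$ does not depend on $x$. Then $U_F$ is admissible, with diagonal value $\mathbb E^\Omega[F]$.

Call $U$ *harmonic* if
$$U(\chi,x,y)=\mathbb E_{x,y}\big[U(g_t\circ\chi,x_t,y_t)\big].\tag{4.2}$$

**Lemma 4.4.** *If $F$ is supported in $B_r$, then $U_F$ satisfies (4.2) whenever $\rho e^{-t}\ge4r$.*

*Proof.* The domain $\chi^{-1}(D_t)$ has conformal radius $\rho e^{-t}$, so it contains $B_r$. The only curves that meet it are the unexplored loops and the curve being traced. Now apply Proposition 2.1(b). ∎

### 4.3 Existence of the expansion

**Proposition 4.5.** *Let $F$ be smooth and $A>0$. For $m\in\mathbb Z$, set*
$$U_m(\chi,x,y)=\int_0^{2\pi}e^{-im\varphi}\,U_F\big(\chi(e^{i\varphi}\cdot),x,y\big)\,\frac{d\varphi}{2\pi}.$$
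*There is an admissible harmonic function $\tilde U_m$ of polynomial type such that*
$$U_m=\tilde U_m+O(\rho^{-A}),\qquad \mathbb E^\Omega[F]=\sum_{|m|<A}U_m(\chi,x,x)+O(\rho^{-A}).$$
*The errors are uniform over uniformising maps with $\rho$ large, and over $x,y$.*

*Proof. Step 1: Taylor expansion.* Write $\chi=\chi_1\Phi$, where $\Phi(z)=z+\sum_k\alpha_kz^k$. Then $U_F$ is the average of $F(\Phi^{-1}\Gamma)$ in the round disk $B_\rho$, with a chord when $x\ne y$. For each $N$, we have in $\mathcal H$
$$\Phi=z+\sum_{k\le N}\alpha_kz^k+O(\rho^{-N}).$$
By Definition 4.2, $U_F$ therefore equals a polynomial of degree less than $N$ in the $\alpha_k,\bar\alpha_k$, up to $O(\rho^{-N})$. The coefficients are bounded functions of $(\chi_1,x,y)$.

On the diagonal, these coefficients depend only on $\rho$. The Taylor polynomial then contains only spins $|m|<N$. Taking $N=\lceil A\rceil$ proves the second claim.

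For the first claim, fix $m$ and take $N\ge2A+3$. Rotate so that $x=1$. Let $\mathcal P$ be the Banach space of functions
$$(\chi_1/|\chi_1|)^m\,p(\beta,\bar\beta,\theta),$$
where $p$ is a polynomial of degree less than $N$ whose coefficients are bounded measurable functions of $\theta$. We have shown that
$$U_m=p_s+O(e^{-Ns})\quad\text{when }\rho=e^s,\tag{4.3}$$
for a bounded family $p_s\in\mathcal P$, $s\ge s_0$.

*Step 2: a compact semigroup.* Set $\tilde g_t=g_t/x_t$ and
$$(P_tp)(\chi,\theta)=\mathbb E_\theta\big[p(\tilde g_t\circ\chi,\theta_t)\big].$$
The coefficient $\beta_k(g\circ\chi)$ is a polynomial, of degree $k-1$, in the quantities $\beta_l(g)$ and $g'(0)^{1-l}\beta_l(\chi)$. The $\beta_l(\tilde g_t)$ are bounded and $|\tilde g_t'(0)|\ge1$. Hence $P_t$ is a uniformly bounded semigroup on $\mathcal P$. It acts on the vector of coefficients by $p\mapsto\mathbb E_\theta[Q_t\,p(\theta_t)]$, for a bounded random matrix $Q_t$.

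By (P1), $P_t$ has a bounded matrix kernel with respect to $\mu$. It is thus Hilbert–Schmidt on $L^2(\mu)$ and bounded from $L^2(\mu)$ to $\mathcal P$. Writing $P_1=P_{1/3}^3$ shows that $P_1$ is compact on $\mathcal P$.

By Lemma 4.4 and (4.3), $p_{s+t}-P_tp_s=O(e^{-Ns})$ at every $\beta$ arising from a uniformising map. These values contain an open set, so
$$\|p_{s+t}-P_tp_s\|_{\mathcal P}\le Ce^{-Ns}.\tag{4.4}$$

*Step 3: spectral decomposition.* Increase $A$ slightly, so that $P_1$ has no eigenvalue of modulus $e^{-A}$. Let $\Pi$ be the spectral projection onto the eigenvalues of larger modulus. It has finite rank and commutes with every $P_t$.

On the kernel of $\Pi$, we have $\|P_t\|\le Ce^{-At}$. Summing (4.4) over unit steps gives $(1-\Pi)p_s=O(e^{-As})$.

On the range of $\Pi$, the $P_t$ form a measurable semigroup of invertible matrices. So $P_t=e^{-t\Lambda}$ there, and the eigenvalues of $\Lambda$ have real parts less than $A$. By (4.4), $e^{s\Lambda}\Pi p_s$ converges to some $p$ at the rate $e^{(A-N)s}$. Consequently,
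$$p_s=e^{-s\Lambda}p+O(e^{-As}).$$

Define $\tilde U_m=e^{-s\Lambda}p$, with $s=-\log|\chi_1|$. This function is of polynomial type, and it is harmonic by the semigroup property.

An exponential polynomial in $s$ whose decay rates are less than $A$, and which is $O(e^{-As})$, must vanish. Hence $\tilde U_m$ inherits from $U_m$ the symmetry in $x,y$ and the independence of the diagonal value on $x$. ∎

## 5 The spectrum

### 5.1 Behaviour near the diagonal

Let $\mathcal A=\mathcal L+\mathcal X$, where $\mathcal X$ is the derivative along the flow $\partial_t\chi=\chi(x+\chi)/(x-\chi)$. This flow composes $\chi$ on the left, so $\mathcal A$ commutes with all $L_n$ and $\bar L_n$.

A function of polynomial type can be viewed, at $x=1$, as a function $f(\theta)$ with values in a finite-dimensional space of functions of $\chi$. We choose this space to be stable under left composition. The equation $\mathcal AU=0$ then reads
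$$\frac\kappa2(\partial_\theta+M)^2f+\cot\frac\theta2\,\Big(\frac{\kappa-4}2\,\partial_\theta+\frac{\kappa-6}2\,M\Big)f+Xf=0.\tag{5.1}$$
Here $M$ and $X$ are constant matrices, representing $\partial_W$ at fixed $\theta$ and $\mathcal X$ respectively.

**Lemma 5.1.** *Let $U$ be of polynomial type and solve $\mathcal AU=0$ for $0<\theta<2\pi$. Suppose that its limit $u(\chi)$ as $\theta\downarrow0$ is independent of $x$. Then*
$$U=u(\chi)+\sigma(\chi,x)\,\theta^a+O(\theta^2),$$
*where $\sigma$ is smooth, and the expansion may be differentiated. The pair $(u,\sigma)$ determines $U$. The same holds as $\theta\uparrow2\pi$.*

*Proof.* Equation (5.1) has a regular singular point at $0$, with exponents $0$ and $a$. The hypothesis says that $Mf(0)=0$.

If $\kappa<4$, then $1<a<2$. Every solution is of the form $f_0+\theta^af_1$, with $f_0,f_1$ analytic and determined by $f_0(0),f_1(0)$. The terms of order $\theta^{-1}$ in (5.1) give $(\kappa-4)f_0'(0)=(6-\kappa)Mf(0)=0$.

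If $\kappa=4$, then $a=1$. The logarithmic term in the Frobenius expansion is proportional to $Mf(0)$, so it is absent. ∎

Let $\mathcal S$ be the space of admissible functions of polynomial type that solve $\mathcal AU=0$ off the diagonal and satisfy
$$U=u(\chi)+O(|\theta|^2)$$
on both sides of it. This space is stable under $L_n,\bar L_n$ for $n\ge0$, and under complex conjugation. It is therefore the direct sum of its weight spaces $\mathcal S_{h,\bar h}$. By Lemma 5.1, an element of $\mathcal S$ is determined by its diagonal value.

**Proposition 5.2.** *Every admissible harmonic function of polynomial type belongs to $\mathcal S$.*

*Proof.* Take a short interval inside $(0,2\pi)$, so that its exit time has a large exponential moment. By the strong Markov property, (4.2) holds at this exit time. By Itô's formula, the solution of (5.1) with the same values at the endpoints satisfies the same identity. The two functions coincide, so $U$ is smooth off the diagonal and $\mathcal AU=0$.

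Now start at a small $|\theta|$. By Brownian scaling, the hitting time of the diagonal and the displacement of $W$ before that time tend to $0$ in probability. Stopping (4.2) there shows that $U\to u$ as $|\theta|\to0$.

Lemma 5.1 thus applies on both sides of the diagonal. The symmetry in $x,y$ makes the two coefficients $\sigma$ equal. Apply (4.2) from a point $(x,x)$:
$$u(\chi)=\mathbb E[u(g_t\circ\chi)]+\mathbb E\big[\sigma(g_t\circ\chi,x_t)\,|\theta_t|^a\big]+O\big(\mathbb E|\theta_t|^2\big).$$
The first term on the right is $u(\chi)+O(t)$, because the Taylor coefficients of $g_t\circ\chi$ move at bounded speed. The last term is $O(t)$.

By (P2), $t^{-a/2}|\theta_t|^a$ is uniformly integrable and its mean is bounded below. So the middle term is $(\sigma(\chi,x)+o(1))\,\mathbb E|\theta_t|^a$. Since $a<2$, this forces $\sigma=0$. ∎

### 5.2 Primary fields and the operator expansion

**Lemma 5.3.** *The singular elements of $\mathcal S$ are spanned by the functions $\rho^{-\Delta_j}G_j(\theta)$, $j\ge0$.*

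*Proof.* Let $U$ be singular, of dimension $\lambda$ and spin $m$. Its diagonal value depends on $x$ through the factor $x^{-m}$. If $m\neq0$, that value must vanish, and so $U=0$ by Lemma 5.1. This step uses only the behaviour as $\theta\downarrow0$.

Thus $U=|\chi_1|^\lambda\sum_{k\le K}(\log|\chi_1|)^kf_k(\theta)$, with $f_K\ne0$. The equation $\mathcal AU=0$ becomes
$$(\ell+\lambda)f_k=-(k+1)f_{k+1},\qquad f_{K+1}=0.$$
Each $f_k$ is invariant under $\theta\mapsto2\pi-\theta$, and $f_k'=O(|\theta|)$. Since $a<2$, integration by parts against $\mu$ produces no boundary terms.

Pairing the equation for $f_K$ with the complete system $(G_j)$ gives $\lambda=\Delta_j$ and $f_K\propto G_j$ for some $j$. If $K\ge1$, pairing the equation for $f_{K-1}$ with $G_j$ gives $\int G_j^2\,d\mu=0$, which is impossible. ∎

Let $\mathsf p(n)$ be the number of partitions of $n$, with $\mathsf p(n)=0$ for $n\notin\mathbb N$.

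**Theorem 5.4.** *Let $8/3<\kappa\le4$. Then*
$$\dim\mathcal S_{h,\bar h}\le\sum_{j\ge0}\mathsf p(h-h_j)\,\mathsf p(\bar h-h_j).\tag{5.2}$$
*For every smooth observable $F$, there are unique diagonal values $u^F_{h,\bar h}$ of elements of $\mathcal S_{h,\bar h}$ such that, for all $A>0$ and uniformly in $\Omega$,*
$$\mathbb E^\Omega[F]=\sum_{h+\bar h<A}u^F_{h,\bar h}(\Omega)+O(\rho^{-A}).$$
*If $A$ is itself a dimension, the error may contain a power of $\log\rho$.*

*Proof.* For each $j$, choose a linear form $\pi_j$ on $\mathcal S_{h_j,h_j}$ that equals $1$ on $\rho^{-\Delta_j}G_j$. To $U\in\mathcal S_{h,\bar h}$, associate the numbers $\pi_j(YU)$. Here $Y$ runs over a basis of the elements of the enveloping algebra of $\mathfrak n$ that lower the weight by $(h-h_j,\bar h-h_j)$.

If $U\ne0$, some $YU$ is non-zero and singular. By Lemma 5.3, one of these numbers is then non-zero. This proves (5.2).

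The expansion follows from Propositions 4.5 and 5.2. Terms of different weights are distinguished by dilating and rotating $\Omega$, which gives uniqueness. ∎

## 6 The Virasoro structure

### 6.1 Ward identities

For $n\in\mathbb Z$, set
$$\mathcal D_n=x^{n+1}\partial_x+y^{n+1}\partial_y+h_*q_n,\qquad q_n=n(x^n+y^n)-\frac{(x^n-y^n)(x+y)}{x-y}.$$
These operators describe the action of vector fields on two boundary fields of weight $h_*$, after division by their two-point function $\sin^{-2h_*}(\theta/2)$. They satisfy $[\mathcal D_m,\mathcal D_n]=(n-m)\mathcal D_{m+n}$. Each $q_n$ is a symmetric Laurent polynomial divisible by $(x-y)^2$.

Let $G(\theta)$ be smooth on $(0,2\pi)$. By the Poincaré–Birkhoff–Witt theorem, there is a unique bilinear form $\mathsf B_G$ on $M_\eta$, with values in functions of $(x,y)$, such that $\mathsf B_G(|\eta\rangle,|\eta\rangle)=G$ and
$$\mathsf B_G(L_{-n}v',v)-\mathsf B_G(v',L_nv)=\mathcal D_n\mathsf B_G(v',v).\tag{6.1}$$
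Define
$$U[G;v,v']=\mathsf B_G\big(R(\bar\chi)v',R(\chi)v\big).$$
The operators $L_n$ and $\bar L_n$, $n\ge0$, act on this function by acting on $v$ and $v'$ respectively.

**Lemma 6.1.** *If $\ell G=-2\eta G$, then $\mathcal A\,U[G;v,v']=0$ for all $v,v'\in M_\eta$.*

*Proof.* This is the null-vector calculation of [BPZ, BB], which we give in our normalisation. Write $\mathsf B_G(v',v)=(v',\Psi v)$, so that (6.1) reads $[L_n,\Psi]=\mathcal D_n\Psi$.

The Loewner vector field is $z+2\sum_{k\ge1}x^{-k}z^{k+1}$. Hence $\mathcal A\,U[G;v,v']=(R(\bar\chi)v',\Xi R(\chi)v)$, where
$$\Xi=\mathcal L\Psi+\Psi T_++T_-\Psi,\qquad T_\pm=L_0+2\sum_{k\ge1}x^{\mp k}L_{\pm k}.$$
The Virasoro relations give $[L_n,\Xi]-(\mathcal D_n+2nx^n)\Xi=Z_n\Psi$, with
$$Z_n=[\mathcal L,\mathcal D_n]-2nx^n\mathcal L+\sum_l\big(\operatorname{sgn}l-\operatorname{sgn}(l-n)\big)(2n-l)\,x^{n-l}\mathcal D_l+\frac c6(n^3-n)x^n .$$
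In particular,
$$Z_1=[\mathcal L,\mathcal D_1]-2x\mathcal L+2x\mathcal D_0+\mathcal D_1,$$
$$Z_2=[\mathcal L,\mathcal D_2]-4x^2\mathcal L+4x^2\mathcal D_0+6x\mathcal D_1+2\mathcal D_2+cx^2 .$$
Substitute $q_0=q_1=0$, $q_2=(x-y)^2$ and
$$\mathcal L=-\frac\kappa2(x\partial_x)^2+\frac{x+y}{x-y}\Big(y\partial_y-\frac{\kappa-6}2\,x\partial_x\Big).$$
One finds $Z_1=0$. In $Z_2$, the derivative terms cancel because $2\kappa h_*=6-\kappa$. What remains is $(c-(3\kappa-8)h_*)x^2=0$. Inverting $x$ and $y$ gives $Z_{-1}=Z_{-2}=0$.

The matrix element of $\Xi$ between highest-weight vectors is $\ell G+2\eta G=0$. Since $L_{-1}$ and $L_{-2}$ generate $M_\eta$ from $|\eta\rangle$, induction on the level gives $\Xi=0$. ∎

The vector field in $\mathcal D_n$ is tangent to the diagonal, and $q_n=O(|\theta|^2)$. So if $G$ is analytic at $0$ with $G=1+O(\theta^2)$, induction in (6.1) gives
$$\mathsf B_G(v',v)=(v',v)+O(\theta^2).\tag{6.2}$$

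**Proposition 6.2.** *The map $v\otimes v'\mapsto U[G_j;v,v']$ embeds $V_j\otimes V_j$ in $\mathcal S$. The diagonal value of the image of $v\otimes v'$ is $\langle v\otimes v'\rangle_\Omega$.*

*Proof.* The function $G_j$ is a symmetric Laurent polynomial in $x,y$, and the $\mathcal D_n$ preserve such polynomials. By Lemma 6.1 and (6.2), $U[G_j;v,v']$ lies in $\mathcal S$ and has diagonal value (2.2).

The diagonal value vanishes when $v$ or $v'$ is in the radical. By Lemma 5.1, the map therefore descends to $V_j\otimes V_j$. Its kernel is graded and $\mathfrak n$-stable. If it were non-zero, it would contain the highest-weight vector, whose image is non-zero. ∎

Let $\mathcal K\subset\mathcal S$ be the sum of these images.

### 6.2 Absence of other fields

**Theorem 6.3.** *If $\kappa$ is irrational, then $\mathcal S=\mathcal K\cong\bigoplus_jV_j\otimes V_j$. For every $\kappa\in(8/3,4)$, the spaces $\mathcal S$ and $\mathcal K$ agree in dimensions at most $2$. Consequently, (3.1) and (3.2) hold.*

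*Proof.* For irrational $\kappa$, the $h_j$ are distinct modulo $\mathbb Z$. So only one $j$ contributes to each weight in (5.2), and $\mathcal S_{h_j,h_j}$ is one-dimensional.

The same is true in dimensions at most $2$ for every $\kappa<4$, since $1/3<h_1<1$ and $\Delta_2>4$. At the levels concerned, the radical of $M_0$ is generated by $S_0|0\rangle=L_{-1}|0\rangle$, because $c\ne0$, and the radical of $M_{h_1}$ is trivial. We may therefore treat the two cases together. Fix $j$ and put $s=2j+1$.

*Step 1: a solution that does not belong to $\mathcal S$.* Let $G^\eta$ be the solution of $\ell G=-2\eta G$ with $G^\eta=1+O(\theta^2)$ as $\theta\downarrow0$. It is analytic in $\eta$, and $G^{h_j}=G_j$. With $\theta'=2\pi-\theta$, write
$$G^\eta(\theta)=C_0(\eta)\,G^\eta(\theta')+C_1(\eta)\,H^\eta(\theta'),\tag{6.3}$$
where $H^\eta(\theta')=\theta'^a(1+O(\theta'))$ is the other Frobenius solution.

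Green's identity shows that $C_1(\eta)$ is a non-zero constant times $(\eta-h_j)\int G^\eta G_j\,d\mu$. Hence $C_1(h_j)=0$ and $C_1'(h_j)\ne0$.

Keep the operator $S_j$ fixed, and set
$$U^\eta=U\big[G^\eta;S_j|\eta\rangle,|\eta\rangle\big],\qquad U^*=\partial_\eta U^\eta\big|_{\eta=h_j}.$$
By Proposition 6.2, $U^{h_j}=0$. It follows that $U^*$ has weight $(h_j+s,h_j)$. It solves $\mathcal AU^*=0$ and equals an $x$-independent function plus $O(\theta^2)$ as $\theta\downarrow0$.

For $n\ge1$, we have $\bar L_nU^*=0$. Also $L_nS_j|\eta\rangle$ is divisible by $\eta-h_j$, so $L_nU^*\in\mathcal K$.

Next consider $\theta'\downarrow0$. The first term of (6.3) contributes to $U^*$ a function analytic in $\theta'$. The second contributes $C_1'(h_j)$ times the function built from $H^{h_j}(\theta')$.

On the leading coefficient of a function of order $\theta'^a$, the operator $\mathcal D_n$ acts as $x^n(x\partial_x+na)$. So the coefficient of $\theta'^a$ in $U^*$ is
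$$C_1'(h_j)\;|\chi_1|^{2h_j}\chi_1^s\;T\big(|h_j\rangle,S_j|h_j\rangle\big).$$
This is non-zero by (F2). Since $a$ is not an integer, $U^*\notin\mathcal S$.

*Step 2: the weight $(h_j+s,h_j)$.* The space $\mathcal S\oplus\mathbb CU^*$ is $\mathfrak n$-stable. By the first step in the proof of Lemma 5.3, its singular elements have spin $0$, and so they lie in $\mathcal S$. The proof of (5.2) therefore applies to this larger space, and gives
$$\dim\mathcal S_{h_j+s,h_j}\le\mathsf p(s)-1.$$
The right side is the dimension of $V_j$ at level $s$. Thus $\mathcal S_{h_j+s,h_j}\subset\mathcal K$.

The transpose $S_j^{\mathsf t}$ annihilates level $s$ of $V_j$, so it annihilates $\mathcal S_{h_j+s,h_j}$. By complex conjugation, $\bar S_j^{\mathsf t}$ annihilates $\mathcal S_{h_j,h_j+s}$.

*Step 3: all weights.* Let $U\in\mathcal S_{h_j+N,h_j+\bar N}$. Define a linear form on level $(N,\bar N)$ of $M_{h_j}\otimes M_{h_j}$ by
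$$Y\big(|h_j\rangle\otimes|h_j\rangle\big)\longmapsto\pi_j(Y^{\mathsf t}U),$$
where $Y$ is a polynomial in the $L_{-n},\bar L_{-n}$, $n\ge1$. This form determines $U$, as in Theorem 5.4.

By (F1), the kernel of the projection onto $V_j\otimes V_j$ is spanned by the vectors with $Y=Y'S_j$ or $Y=Y'\bar S_j$. In the first case, $Y'^{\mathsf t}U$ has weight $(h_j+s,h_j)$, so Step 2 gives $Y^{\mathsf t}U=0$. The second case is the same.

The form therefore descends to $V_j\otimes V_j$. Hence the dimension of the weight space of $\mathcal S$ is at most that of $\mathcal K$, and the two are equal. ∎

### 6.3 Every field occurs

We use three further results, all for $8/3<\kappa<4$.

- **(R1)** Whole-plane CLE is Möbius invariant [KW]. The intensity $\nu$ of its loops surrounding $0$ is a multiple of the SLE$_\kappa$ loop measure on such loops [ACSW2].
- **(R2)** [ARS] For a loop $\gamma\subset\mathbb D$ surrounding $0$, let $t(\gamma)=\log(1/r)$, where the region between $\gamma$ and $\partial\mathbb D$ is conformally $\{r<|z|<1\}$. Put $z_0=4/\kappa-1$ and $z=(z_0^2-8\lambda/\kappa)^{1/2}$. For $\lambda\ge0$, the $k$-th CLE loop around $0$ satisfies
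$$\mathbb E\big[e^{-\lambda t(\gamma_k)}\big]=C_\kappa\,\frac{\sin(\pi\kappa z/4)}z\Big(\frac{\cos\pi z_0}{\cos\pi z}\Big)^k,\qquad C_\kappa>0 .$$
- **(R3)** [BJ], read after the inversion $z\mapsto1/z$. The derivatives of functions of $\gamma$ along the vector fields $z^{n+1}\partial_z$, $n\ge1$, and their conjugates, preserve $\mathcal T$. Their transposes with respect to $\nu$ are, up to sign, the negative modes of two commuting Virasoro representations of central charge $c$. For these, $\operatorname{cap}(\gamma)^\Delta$ is a highest-weight vector of weight $(\Delta/2,\Delta/2)$.

**Theorem 6.4.** *Let $\kappa$ be irrational. Every homogeneous element of $\bigoplus_jV_j\otimes V_j$ is the term of its weight in the expansion of $F_f$, for some $f\in\mathcal T$. For every $\kappa\in(8/3,4)$, the coefficient $a_1$ in (3.2) is non-zero for some $F_f$.*

*Proof.* Let $a_j(F)$ be the coefficient of the primary field $\rho^{-\Delta_j}$. For irrational $\kappa$, no other field has dimension $\Delta_j$.

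*Step 1: the primary coefficient.* For $f,f'\in\mathcal T$ and $\varepsilon$ small, consider in whole-plane CLE
$$\mathbb E\sum_{\gamma,\gamma'}f(\gamma/\varepsilon)\,f'(1/\gamma').$$
This is symmetric in $f$ and $f'$, by invariance under $z\mapsto\varepsilon/z$.

Condition on $\gamma'$ and apply (3.1) in its interior. The coefficient of $\varepsilon^{\Delta_j}$ is $a_j(F_f)\int f'\operatorname{cap}^{\Delta_j}d\nu$. The symmetry therefore gives a constant $b_j$ such that
$$a_j(F_f)=b_j\int f\,\operatorname{cap}^{\Delta_j}\,d\nu\qquad(f\in\mathcal T).\tag{6.4}$$

*Step 2: $b_j\ne0$.* Choose a non-zero smooth function $\omega\ge0$ with compact support in $(\log10,\infty)$. Set
$$\mathcal N(R)=\mathbb E^{B_R}\sum_{\gamma\text{ surrounding }0}\omega\big(t(\gamma/R)-\log R\big).$$
The contributing loops have capacity in a fixed compact subset of $(0,\infty)$.

In the exterior coordinate of $\gamma$, the circle $\partial B_R$ is, after rescaling, an analytic perturbation of a circle. Solving the Dirichlet problem for the annulus by a Neumann series gives, uniformly over these loops,
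$$t(\gamma/R)-\log R=-\log\operatorname{cap}(\gamma)+\sum_{k\ge2}R^{-k}m_k(\gamma).$$
The $m_k$ are polynomials in $\operatorname{cap}(\gamma)$ and the $d_l,\bar d_l$. There is no term of first order, because to that order the perturbation is a translation.

By Lemma 2.2, it follows that
$$\mathcal N(R)=\sum_{k<A}R^{-k}\,\mathbb E^{B_R}[F_{f_k}]+O(R^{-A}),$$
with $f_k\in\mathcal T$ and $f_1=0$. So $\mathcal N(R)$ has an expansion in powers of $R$. Since the $\Delta_i$ are distinct modulo $\mathbb Z$, the coefficient of $R^{-\Delta_j}$ is $a_j(F_{f_0})$.

On the other hand, summing (R2) over $k$ gives, for $\lambda>0$,
$$\int_0^\infty R^{-\lambda-1}\mathcal N(R)\,dR=C_\kappa\,\frac{\sin(\pi\kappa z/4)}z\,\frac{\cos\pi z_0}{\cos\pi z-\cos\pi z_0}\int e^{\lambda u}\omega(u)\,du .$$
At $\lambda=-\Delta_j$ we have $z=\pm(2j-z_0)$. The denominator vanishes there, while $\sin(\pi\kappa z/4)=\pm\sin(\pi\kappa(2j+1)/4)\ne0$. The right side thus has a pole, which forces $a_j(F_{f_0})\ne0$.

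For $j=1$, this argument needs only (3.2) and $\sin(3\pi\kappa/4)\ne0$. It is therefore valid for every $\kappa\in(8/3,4)$, which proves the last assertion of the theorem.

*Step 3: descendants.* Fix $(N,\bar N)$, and expand $f(\Phi^{-1}\gamma)$ in the coefficients $\alpha_k,\bar\alpha_k$ of $\Phi$. The Taylor coefficients of bidegree $(N,\bar N)$ are functions $Yf\in\mathcal T$. The operators $Y$ span the corresponding part of the enveloping algebra of $\mathfrak n$.

Compare Step 1 of Proposition 4.5 with (3.1). We find that $a_j(F_{Yf})$ is the coefficient of $\rho^{-\Delta_j}$ times the corresponding monomial in $\alpha,\bar\alpha$ in the expansion of $F_f$. Such a term has weight $(h_j+N,h_j+\bar N)$. Hence the linear map
$$f\longmapsto\big(a_j(F_{Yf})\big)_Y$$
factors through $f\mapsto u^{F_f}_{h_j+N,h_j+\bar N}$.

By (6.4) and (R3), the rank of this map is the dimension of level $(N,\bar N)$ in the highest-weight module generated by $\operatorname{cap}^{\Delta_j}$. That module has $V_j\otimes V_j$ as a quotient. So the rank is at least $\dim\mathcal K_{h_j+N,h_j+\bar N}$, and $f\mapsto u^{F_f}_{h_j+N,h_j+\bar N}$ is onto. ∎

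## 7 Universality and point-supported objects

In [D, §7], an object is a limit of linear combinations of events. A local field is also required to transform into finitely many other fields under changes of coordinate. We formulate these two ideas as follows.

**Definition 7.1.** An *object supported on $0$* is a limit $U=\lim_nU_{F_n}$, where $F_n$ is an integrable observable supported in $B_{r_n}$ and $r_n\to0$. The convergence is pointwise, and bounded when $\rho$ stays in a compact subset of $(0,\infty)$.

The object is a *local field* if it is one of finitely many objects $U^1,\dots,U^d$ such that
$$U^i(\chi\circ\Phi,x,y)=\sum_lQ_{li}(\Phi)\,U^l(\chi,x,y)$$
whenever $\chi$ and $\chi\circ\Phi$ are uniformising maps. Here $Q$ is a continuous representation of the group of $k$-jets of conformal germs, for some $k$.

The $F_n$ need not be smooth. They may, for instance, be linear combinations of indicator functions. We require convergence also in the presence of a chord, which is the situation seen after exploring part of the configuration.

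**Theorem 7.2.** *Every local field belongs to $\mathcal S$. If $\kappa$ is irrational, the space of local fields is exactly*
$$\bigoplus_{j\ge0}V_j\otimes V_j,$$
*with averages given by (2.2).*

*Proof.* An object is admissible. It is harmonic by Lemma 4.4 and bounded convergence. Taking $\chi=\mathrm{id}$ in the transformation law gives
$$U^i(\Phi,x,y)=\sum_lQ_{li}(\Phi)\,U^l(\mathrm{id},x,y).$$
The jets tangent to the identity act unipotently in $Q$, because $[L_0,L_n]=-nL_n$. Hence the matrix elements of $Q$ are sums of terms of the form (2.1), and $U^i$ is of polynomial type. By Proposition 5.2, it belongs to $\mathcal S$. For irrational $\kappa$, Theorem 6.3 gives $\mathcal S=\mathcal K$.

Conversely, let $\phi\in\mathcal K$ have dimension $\Delta$ and spin $m$. By Theorem 6.4, it is a term in the expansion of some $F$. Replace $F$ by its Fourier component of spin $m$ under rotations.

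Let $\mathsf d$ be the operation that shrinks an observable by a factor $2$. It multiplies a term of dimension $\lambda$ by $2^{-\lambda}$. Set
$$F_n=2^{n\Delta}\,\mathsf d^{\,n}\prod_{\lambda<\Delta}\frac{\mathsf d-2^{-\lambda}}{2^{-\Delta}-2^{-\lambda}}\;F,$$
where the product runs over the finitely many dimensions below $\Delta$. By Proposition 4.5, $U_{F_n}$ converges to $\phi$ in the sense required.

The transformation law of $\phi$ is given by $R(\Phi)\otimes R(\bar\Phi)$ on finitely many levels. The fields at those levels are objects by the same construction. ∎

In particular, consider any $\kappa\in(8/3,4)$ and any local field of weight $(2,0)$. By Theorem 6.3 and (6.1), it is a multiple of
$$\frac c{12}\{\chi,0\}+h_*\,\chi'(0)^2\Big(\frac1x-\frac1y\Big)^2 .$$
So all constructions of such a field give the same stress-energy tensor, up to normalisation. There is no local field of weight $(1,0)$ or $(1,1)$.

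## 8 Discussion

### 8.1 Why the arm exponents cancel

If one conditions on entire loops, the loops that cross the support of $F$ must be treated separately, and each crossing pattern brings its own exponent. The exploration avoids this. It stops at a prescribed conformal radius, possibly in the middle of a loop, and its state always has just two marked points. All crossings of the support are absorbed into the bounded function $U_F$. The possible exponents are then dictated by the diffusion $\theta_t$, and smoothness of $F$ reduces the remaining dependence on the domain to polynomials.

### 8.2 The role of orientation

Definition 4.1 does not let an observable know which side of an arc is the inside of its loop. This restriction matters. By [MWW], the regularised number of loops surrounding $z$ has mean proportional to the logarithm of the conformal radius at $z$. Its derivative in $z$ has an average proportional to $\chi''(0)/\chi'(0)$. This has weight $(1,0)$ and does not lie in $\mathcal K$.

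Doyon's proposal would therefore fail if such derivatives counted as point-supported objects. In our proof, the restriction enters through the symmetry between $x$ and $y$.

### 8.3 Perspectives

Several questions remain open. For rational $\kappa$, we have the exponents and the bound (5.2), but not the full module structure, and logarithms are not excluded. We have not shown that the expansion converges, or that it holds for every bounded observable. Finally, our results concern averages in simply connected domains. The next step would be to construct joint correlation functions of the fields $V_j\otimes V_j$, and to derive their null-vector equations from the loops.
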